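# Independent sets without decompositions: long induced paths and mim-width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Maximum Weight Independent Set (MWIS) is solvable in polynomial time on $P_t$-free graphs of bounded clique number, for every fixed $t$. This was known for $t\le 7$. The same algorithm solves MWIS in polynomial time on graphs of bounded mim-width when no decomposition is given, which settles an open problem. It never computes a decomposition, and for mim-width this is unavoidable: for every constant $K\ge3$, it is NP-hard to distinguish linear mim-width at most $2$ from sim-width at least $K$.

## 1. Introduction

The satisfying assignments of a monotone 2-CNF are the complements of the independent sets of its graph. Razgon [20] bounded the OBDD size of such a formula using a trace lemma: across a cut of small width, the neighbourhood of an independent set is already the neighbourhood of a few of its members. The usual way to exploit such a lemma is to find a decomposition and run dynamic programming on it. We show that finding the decomposition is intractable, even approximately, and that MWIS can be solved without it. Our method also applies beyond bounded width.

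### Definitions

Graphs $G=(V,E)$ have $n$ vertices, and $N(S)=\bigcup_{v\in S}N(v)$. A graph is *$P_t$-free* if it has no induced path on $t$ vertices.

For $A\subseteq V$, let $\operatorname{mim}(A)$ be the largest $r$ for which there are $a_1,\dots,a_r\in A$ and $b_1,\dots,b_r\notin A$ with $a_ib_j\in E$ exactly when $i=j$. Define $\operatorname{um}(A)$ by also requiring the $a_i$ to be pairwise nonadjacent. Define $\operatorname{sim}(A)$ by requiring this of both the $a_i$ and the $b_i$.

A *branch decomposition* is a subcubic tree with leaf set $V$. Each of its edges defines a cut of $V$. Minimising over decompositions the largest value of mim, um or sim on a side of a cut gives the *mim-width* [22], the *Omim-width* [12] and the *sim-width* [16]. Minimising over vertex orders the largest value of mim or um on a prefix gives the *linear mim-width* and Razgon's parameter $lu(G)$. Of these five parameters, sim-width is the smallest and linear mim-width the largest. Omim-width is at most mim-width.

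### Results and previous work

Whether MWIS is polynomial on $P_t$-free graphs is a central open problem in algorithmic graph theory. Polynomial algorithms are known for:

- $t=5$, by Lokshtanov, Vatshelle and Villanger [17];
- $t=6$, by Grzesik, Klimošová, Pilipczuk and Pilipczuk [14];
- $t=7$ without triangles, by Brandstädt and Mosca [9];
- $t=7$ with bounded clique number, by Chudnovsky, Czyżewska, Kluk, Pilipczuk and Rzążewski [11].

For general $t$, Gartland and Lokshtanov [13] gave a quasipolynomial algorithm, improved to $n^{O(\log^2 n)}$ by Pilipczuk, Pilipczuk and Rzążewski [18]. To our knowledge, polynomial time was open even for triangle-free $P_8$-free graphs.

**Theorem 1.** For all fixed $t$ and $s$, MWIS is solvable in polynomial time on $P_t$-free graphs of clique number at most $s$.

Given a decomposition of mim-width $k$, MWIS is solvable in time $n^{O(k)}$ [5, 10]. Without one, the best bound was $n^{O(k\log^2 n)}$, due to Bergougnoux, Korhonen and Razgon [7]. They state polynomial time for bounded mim-width as an open problem.

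**Theorem 2.** There is an algorithm that, given only a weighted graph $G$ and an integer $k$, returns an independent set in time $n^{8k}$ times a fixed polynomial in the input size. The set has maximum weight whenever $G$ has mim-width, or even just Omim-width, at most $k$.

Bergougnoux, Bonnet and Duron [6] proved it NP-hard to distinguish linear mim-width at most $1211$ from sim-width at least $1216$. Dupré la Tour, Lafond and Ndiaye [12] proved it NP-hard to recognise (linear) mim-width at most $2$. Bonnet [8] ruled out polynomial-time constant-factor approximation unless $\mathrm P=\mathrm{NP}$. These results leave open an algorithm that finds, in time $n^{g(k)}$, a decomposition of width $f(k)$ for a graph of width $k$.

**Theorem 3.** For every constant $K\ge3$, it is NP-hard to distinguish graphs of linear mim-width at most $2$ from graphs of sim-width at least $K$.

So unless $\mathrm P=\mathrm{NP}$, no such algorithm exists for any $f$ and $g$, for any of the five parameters.

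## 2. The algorithm

We may assume the weights are positive integers. Number the vertices and replace $w(v_i)$ by $2^nw(v_i)+2^{i-1}$. Distinct sets now have distinct weights, and the new optimum is also an old optimum.

For $H\subseteq V$, let $\operatorname{opt}(H)$ be the heaviest independent subset of $H$. Put $I=\operatorname{opt}(V)$, which is a maximal independent set. The *boundary* of $Y\subseteq I$ is
$$\partial Y=N(Y)\cap N(I\setminus Y).$$

**Lemma 4.** If $Y\subseteq I$ and $Y\subseteq H\subseteq V\setminus\partial Y$, then $Y\subseteq\operatorname{opt}(H)$.

*Proof.* Let $P=\operatorname{opt}(H)$ and $W=P\cap(Y\cup N(Y))$. The set $(P\setminus W)\cup Y$ is independent and lies in $H$, so $w(Y)\le w(W)$.

The set $W$ is disjoint from $I\setminus Y$. It has no neighbour there, because it avoids $\partial Y$. Hence $(I\setminus Y)\cup W$ is independent, and $w(W)\le w(Y)$. The two weights are equal, so $W=Y$. ∎

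A *hierarchy* on $I$ is a rooted binary tree with leaf set $I$. We identify each node with the set of leaves below it. A set $Z$ *shields* $Y$ if
$$\partial Y\subseteq Z\subseteq V\setminus I.$$

**Theorem 5.** Given $G$, $w$ and a nonempty family $\mathcal Z$ of vertex sets, one can compute an independent set in time $|\mathcal Z|^4$ times a polynomial in the size of $(G,w)$. If some hierarchy on $I$ has every node shielded by a member of $\mathcal Z$, the output is $I$.

*Proof.* Let $\mathcal Z'=\{Z_1\cup Z_2:Z_1,Z_2\in\mathcal Z\}$. For each $Z\in\mathcal Z'$ we keep an independent set $P_Z$, initially empty. We run $n$ rounds. The *donors* of a round are all singletons and all sets $P_{Z'}$ as they stand at the start of that round. In each round, for every $Z\in\mathcal Z'$ and every donor $Q$ in turn, we set
$$P_Z\leftarrow\operatorname{opt}\big((P_Z\cup Q)\setminus Z\big).$$
A union of two independent sets induces a bipartite graph, so each update is one maximum-flow computation. At the end we output the heaviest $P_Z$.

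We claim that if a node $Y$ has height $h$ and $Z\in\mathcal Z'$ shields $Y$, then $Y\subseteq P_Z$ from the end of round $h+1$ onwards. By Lemma 4, an update yields $Y\subseteq P_Z$ whenever the donor or the old $P_Z$ contains $Y$. So it suffices to find a donor containing $Y$ in round $h+1$.

For a leaf, use the singleton. Otherwise let $Y_1,Y_2$ be the children of $Y$, shielded by $Z_1,Z_2\in\mathcal Z$. The set $Z_1\cup Z_2$ shields both children. By induction, $P_{Z_1\cup Z_2}$ contains $Y_1\cup Y_2=Y$ after round $h$. This proves the claim.

The root $I$ has height less than $n$. Hence some $P_Z$ ends up containing $I$, and so equals $I$. ∎

Optimising over the union of two solutions is the *optimised crossover* heuristic of Balas and Niehaus [4] and of Aggarwal, Orlin and Tai [2]. Shields resemble the containers of Abrishami et al. [1]. The difference is that a shield need not tell the algorithm which vertices lie on which side of the cut.

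### Proof of Theorem 2

Apply Theorem 5 to $\mathcal Z=\{N(S):|S|\le2k\}$. Take a branch decomposition of Omim-width at most $k$. Root it by subdividing an edge, and restrict it to the leaves in $I$. This gives a hierarchy in which every non-root node has the form $Y=I\cap A$, where $A$ is a side of a cut.

We now use Razgon's trace argument [20]. Choose a minimal $J\subseteq Y$ with $N(J)\setminus A=N(Y)\setminus A$. By minimality, each vertex of $J$ has a neighbour outside $A$ that is adjacent to no other vertex of $J$. Hence $|J|\le\operatorname{um}(A)\le k$. Symmetrically, some $J'\subseteq I\setminus Y$ of size at most $k$ satisfies $N(J')\cap A=N(I\setminus Y)\cap A$.

Then $N(J\cup J')$ contains $\partial Y$ and avoids $I$, so it shields $Y$. The root is shielded by $\emptyset$. ∎

## 3. Graphs without long induced paths

Call $D\subseteq V$ *$r$-definable* if there is a set $S$ of at most $r$ vertices such that whether $b\in D$ depends only on $N(b)\cap S$. For fixed $r$, all $r$-definable sets can be listed in polynomial time. A union of $m$ such sets is $mr$-definable.

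**Theorem 6.** For all $t\ge3$ and $c$ there is $R$ with the following property. If $G$ is connected, $P_t$-free and $c$-colourable, then every maximal independent set $I$ has a hierarchy whose nodes are all shielded by $R$-definable sets.

By Gyárfás [15], a $P_t$-free graph of clique number at most $s$ is $(t-1)^{s-1}$-colourable. So Theorem 1 follows by applying Theorem 5 to each component, with $\mathcal Z$ the family of all $R$-definable sets.

The rest of this section proves Theorem 6. None of its constructions needs to be efficient. Fix $G$, $I$ and a partition of $V\setminus I$ into independent sets $V_1,\dots,V_c$. All constants may depend on $t$ and $c$, and "measure" means probability measure.

The plan is to describe each boundary by a few vertices of $I$. Lemma 9 turns such a description into a definable shield. Lemma 10 splits the graph so that each piece can forget a fixed fraction of the describing vertices.

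### 3.1 Tools

Two vertex sets *touch* if they intersect or an edge joins them.

**Lemma 7.** Let $Q_1,\dots,Q_{t+1}$ be connected vertex sets such that consecutive ones intersect. Then $Q_l$ and $Q_{l'}$ touch for one of the $\binom t2$ pairs with $|l-l'|\ge2$.

*Proof.* Suppose not. Label each vertex of the union by the least index of a set containing it. Adjacent vertices have labels differing by at most one. A shortest path from $Q_1$ to $Q_{t+1}$ within the union starts at label $1$ and ends at a label at least $t$. It is an induced path with at least $t$ vertices, a contradiction. ∎

We use the minimax theorem and two standard facts about a set system $\mathcal F$ of VC-dimension at most $d$ on a finite ground set.

- **Sauer–Shelah.** $\mathcal F$ has at most $(m+1)^d$ traces on any $m$ points.
- **Sampling** (Vapnik–Chervonenkis [21]). For every measure $\nu$ and $\varepsilon>0$, there is a measure $\nu'$ with $|\nu(F)-\nu'(F)|<\varepsilon$ for all $F\in\mathcal F$. Its support is contained in that of $\nu$ and has size bounded in terms of $d$ and $\varepsilon$. We call $\nu'$ an *$\varepsilon$-approximation* of $\nu$.

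**Lemma 8.**

(a) The system $\{N(v):v\in V\}$ has VC-dimension at most a constant $d$.

(b) Fix $j$, and let $\mathcal D$ be a family of sets, each of the form $D$ or $D\setminus V_j$ with $D$ $r$-definable. Let $\lambda$ be a measure on $\mathcal D$. The vertices that lie in a $\lambda$-random set with probability at least $\varepsilon$ can be covered by a number of members of $\mathcal D$ bounded in terms of $r$ and $\varepsilon$.

*Proof.* (a) Choose $m$ with $2^m/c>(m+1)^t$. A shattered set of size $cm$ would contain an independent set $X$ of size $m$. Some colour class of $G$ realises at least $2^m/c$ traces on $X$. By Sauer–Shelah, these traces shatter some $x_0,\dots,x_t\in X$. Choose $y_l$ in that class with trace $\{x_{l-1},x_l\}$ on these vertices. Then $x_0y_1x_1\dots y_tx_t$ is an induced path, a contradiction.

(b) On the ground set $\mathcal D$, consider the sets $F_b=\{D\in\mathcal D:b\in D\}$. The trace of $F_b$ on any $m$ members is determined by whether $b\in V_j$ and by the adjacency of $b$ to at most $rm$ vertices. So there are at most $2(rm+1)^d$ traces, which bounds the VC-dimension in terms of $r$ and $d$. The support of an $\varepsilon$-approximation of $\lambda$ is the required cover. ∎

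### 3.2 Describing boundaries

Call a measure $\nu$ on $V$ *$\varepsilon$-spread* if $\nu(N(u))\le\varepsilon$ for every $u\in I$. Set $\eta=1/(20t^2)$. For $U\subseteq I$ and $i\in[c]$, define
$$\Gamma_i(U)=N(U)\ \cup\ \{b:\text{some $\eta$-spread measure is supported on }N(b)\cap N(U)\cap V_i\}.$$
This set grows with $U$. It avoids $I$, because a measure supported on $N(b)$ gives $N(b)$ mass $1>\eta$.

**Lemma 9.** If $|U|\le m$, then $\Gamma_i(U)$ is contained in an $f(m)$-definable set that avoids $I$, where $f$ depends only on $t$ and $c$.

*Proof.* The set $N(U)$ is $m$-definable and avoids $I$. For each $b\in\Gamma_i(U)\setminus N(U)$, fix a witnessing measure $\nu_b$. For each $v\in N(U)$, fix a neighbour $\pi(v)\in U$. Let $\rho_b$ be the distribution of $\pi(v)$ when $v\sim\nu_b$.

The measures on $U$ can be partitioned into parts of total-variation diameter at most $\eta$, with the number of parts bounded in terms of $m$. We can therefore split $\Gamma_i(U)\setminus N(U)$ into boundedly many groups $X$ such that:

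- $X$ lies in a single class $V_h$;
- the distributions $\rho_b$, $b\in X$, are pairwise within $\eta$.

It suffices to cover one group $X$.

*Claim. For any $b_0,\dots,b_{t+1}\in X$, there are $p\ne p'$ with $\nu_{b_p}(N(b_{p'}))\ge3\eta$.*

Suppose not. Independently for $l=1,\dots,t+1$, draw $v_l\sim\nu_{b_{l-1}}$ and $v_l'\sim\nu_{b_l}$, coupled so that $\pi(v_l)\ne\pi(v'_l)$ with probability at most $\eta$. Put $u_l=\pi(v_l)$ and
$$Q_l=\{b_{l-1},v_l,u_l,v_l',b_l\}.$$

Let $|l-l'|\ge2$ and let $v$ be $v_l$ or $v_l'$. The probability that $v$ is adjacent to $b_{l'-1}$, $b_{l'}$ or $u_{l'}$ is at most $3\eta+3\eta+\eta$. The first two terms come from our supposition. The third holds because $v$ has an $\eta$-spread distribution and is independent of $u_{l'}$.

The probability that some coupling fails or some such adjacency occurs is therefore at most
$$(t+1)\eta+14t(t-1)\eta<1.$$
Fix an outcome in which neither happens. Each $Q_l$ is then connected, and consecutive ones intersect.

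There are no edges among the $b$'s, among the $v$'s, or among the $u$'s, since these lie in $V_h$, $V_i$ and $I$ respectively. There are no edges from the $b$'s to the $u$'s, since $X\cap N(U)=\emptyset$. Hence no edge joins $Q_l$ to $Q_{l'}$ when $|l-l'|\ge2$. These two sets are also disjoint, since a common vertex would have a neighbour in $Q_l$. This contradicts Lemma 7 and proves the claim.

For $b\in X$, let $\nu_b'$ be an $\eta$-approximation of $\nu_b$ for the neighbourhood system, and put
$$D_b=\{x:\nu_b'(N(x))\ge2\eta\}.$$
This set is $r$-definable for a constant $r$. It avoids $I$, and it contains every $x$ with $\nu_b(N(x))\ge3\eta$.

Let $\mu$ be any measure on $X$. Applying the claim to $t+2$ independent samples from $\mu$ shows that some $b$ has $\mu(D_b)\ge(t+2)^{-2}$. By minimax, some measure on the sets $D_b$ covers every vertex of $X$ with probability at least $(t+2)^{-2}$. By Lemma 8(b), boundedly many sets $D_b$ cover $X$. ∎

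### 3.3 A separator that spares one colour class

For $U'\subseteq I$ and $j\in[c]$, put
$$S_j(U')=N(U')\ \cup\ \Big(\bigcup_i\Gamma_i(U')\setminus V_j\Big).$$
This set grows with $U'$ and avoids $I$. The important feature is that it contains a vertex of $V_j$ only if that vertex has a neighbour in $U'$.

**Lemma 10.** There are constants $\kappa$ and $\gamma\in(0,1)$ such that the following holds. For every $j$ and every $U\subseteq I$ with $|U|\ge\kappa$, there is $U'\subseteq I$ with $|U'|\le\kappa$ such that each component of $G-S_j(U')$ contains at most $(1-\gamma)|U|$ vertices of $U$.

The proof starts from an idea of [18]: hit a constant fraction of the induced paths.

*Proof.* Set
$$q=\frac1{2ct^2},\qquad\beta=\frac q{4t^2},\qquad\delta=\frac{\eta\beta q}{4t}.$$
We will take $\kappa\ge1/\delta$. Let $r$ bound the support size of $(\eta\beta/2)$-approximations for the neighbourhood system. A *blocker* is a set of one of two types:

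1. $N(u)$, where $u\in I$;
2. $\{b\notin V_j:\nu(N(b))\ge\beta\}$, where $\nu$ is $\eta\beta$-spread and is supported on at most $r$ vertices of a single class $V_i$.

A *routing* assigns to each $(x,y)\in U^2$ a measure on the induced $x$–$y$ paths. Choosing $(x,y)$ uniformly then gives a random path $Q$, which has fewer than $t$ vertices.

*Claim. For every routing, some blocker meets $Q$ with probability at least $\delta$.*

Assume that no blocker of type 1 does. Then $\Pr[v\in Q]\le2\delta$ for every vertex $v$. Indeed, a vertex outside $I$ lies in some $N(u)$, by maximality of $I$. A path through $u\in I$ either meets $N(u)$ or equals $\{u\}$, and the latter has probability at most $|U|^{-2}\le\delta$.

Choose $x_0,\dots,x_{t+1}\in U$ uniformly and independently, and route each consecutive pair independently. Any two nonconsecutive paths are independent copies of $Q$. By Lemma 7, two independent copies $Q,Q'$ therefore touch with probability at least $2/t^2$.

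They share a vertex with probability at most $2t\delta$. With probability at most $2t\delta$, one of them contains a vertex of $I$ with a neighbour in the other. Since $4t\delta\le1/t^2$, an edge joins $Q\setminus I$ to $Q'\setminus I$ with probability at least $1/t^2$.

Such an edge has an end outside $V_j$. By symmetry and pigeonhole, there is $i$ such that
$$\Pr[\text{some }b\in Q\setminus V_j\text{ has a neighbour in }Q'\cap V_i]\ge q.\tag{1}$$

Put $g(A)=\mathbb E\,|Q'\cap V_i\cap A|$ for $A\subseteq V$. Then $q\le g(V)\le t$, and $g(N(u))\le t\delta$ for all $u\in I$. So the measure $\nu=g/g(V)$ is $(\eta\beta/4)$-spread.

With probability at least $q/2$ over $Q$, the event in (1) has conditional probability at least $q/2$. For such $Q$, some $b\in Q\setminus V_j$ has $g(N(b))\ge q/(2t)$, and hence $\nu(N(b))\ge2\beta$.

Let $\nu'$ be an $(\eta\beta/2)$-approximation of $\nu$. It is $\eta\beta$-spread, and $\nu'(N(b))\ge\beta$ for each such $b$. Its blocker meets $Q$ with probability at least $q/2\ge\delta$. This proves the claim.

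The routings form a product of simplices, and there are finitely many blockers. By minimax, there is a measure $\lambda$ on blockers such that, for every routing, a $\lambda$-random blocker meets $Q$ with probability at least $\delta$. Let $Z$ be the set of vertices that lie in a $\lambda$-random blocker with probability at least $\delta/(2t)$.

Suppose a fraction $\theta$ of the pairs in $U^2$ are connected in $G-Z$. Route those pairs along induced paths of $G-Z$, and the others arbitrarily. An induced path avoiding $Z$ is met with probability at most $\delta/2$. Thus $\delta\le(1-\theta)+\delta/2$, that is, $\theta\le1-\delta/2$. Each component of $G-Z$ therefore contains at most a fraction $\sqrt\theta\le1-\delta/4$ of $U$. Take $\gamma=\delta/4$.

It remains to find a bounded $U'$ with $Z\subseteq S_j(U')$. By Lemma 8(b), boundedly many blockers cover $Z$. For each of type 1, put its vertex $u$ into $U'$. For each of type 2, put into $U'$ one neighbour in $I$ of every vertex in the support of its measure $\nu$.

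If $b$ belongs to one of these type 2 blockers, then $\nu$ conditioned on $N(b)$ is $\eta$-spread and is supported on $N(b)\cap N(U')\cap V_i$. So $b\in\Gamma_i(U')\setminus V_j$. Hence $Z\subseteq S_j(U')$, and $|U'|$ is at most a constant $\kappa$. ∎

### 3.4 Proof of Theorem 6

As in the classical Robertson–Seymour approximation of treewidth, we keep descriptions small by splitting the vertices that describe the current boundary.

Let $m=\lceil c(\kappa+1)/\gamma\rceil$. Call $Y\subseteq I$ *guarded* if there are $U_1,\dots,U_c\subseteq I$ with
$$\sum_i|U_i|\le cm\qquad\text{and}\qquad\partial Y\subseteq\bigcup_i\Gamma_i(U_i).$$
The set $I$ is guarded, since its boundary is empty. We show how to split a guarded set $Y$ with $|Y|\ge2$ into smaller guarded sets.

Choose $j$ with $|U_j|$ largest. If $|U_j|\ge m$, obtain $U'$ from Lemma 10 applied to $j$ and $U_j$. Otherwise let $U'=\emptyset$. In both cases, add one vertex $y\in Y$ to $U'$, and put $Z=S_j(U')$.

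The nonempty sets $Y_C=Y\cap C$, for components $C$ of $G-Z$, partition $Y$. There are at least two parts, because $\{y\}$ is a component.

**Boundaries of unions of parts.** Let $Y'$ be a union of parts, and let $b\in\partial Y'\setminus Z$. All neighbours of $b$ in $I$ lie in the component $C$ containing $b$. One of them is in $Y'$, so $Y_C\subseteq Y'$. Another is outside $Y'$, and hence outside $Y$. So $b\in\partial Y$. We conclude that
$$\partial Y'\subseteq Z\cup\partial Y,\qquad\qquad\partial Y_C\subseteq Z\cup(\partial Y\cap C).\tag{2}$$

**Each part is guarded.** Define
$$U_j^C=(U_j\cap C)\cup U',\qquad U_i^C=U_i\cup U'\quad(i\ne j).$$
If $|U_j|\ge m$, the total size is at most $cm-\gamma m+c(\kappa+1)\le cm$. Otherwise it is at most $c(m-1)+c=cm$.

We have $Z\subseteq\bigcup_i\Gamma_i(U')$, and each $U_i$ with $i\neq j$ has only grown. By (2), it remains to prove
$$\Gamma_j(U_j)\cap C\subseteq\Gamma_j(U_j^C).$$

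Take $b$ in the left-hand side. If $b$ has a neighbour in $U_j$, that neighbour lies in $C$, and we are done. Otherwise some $\eta$-spread measure is supported on $N(b)\cap N(U_j)\cap V_j$. Consider a vertex $v$ in its support.

- If $v\in Z$, then $v\in N(U')$, because $v\in V_j$.
- If $v\notin Z$, then $v\in C$, because $v$ is adjacent to $b$. Its neighbour in $U_j$ then lies in $C$ too.

In both cases $v\in N(U_j^C)$. So the same measure witnesses $b\in\Gamma_j(U_j^C)$.

**The hierarchy.** Starting from $I$, split recursively down to singletons. At each split, join the parts by an arbitrary binary tree. Every node created at the split of $Y$ is a union of parts. By (2), its boundary lies in $\bigcup_i\Gamma_i(U_i\cup U')$, where each $U_i\cup U'$ has size at most $cm+\kappa+1$. By Lemma 9, the node has an $R$-definable shield for $R=c\cdot f(cm+\kappa+1)$.

This proves Theorem 6, and with it Theorem 1. ∎

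## 4. Decompositions cannot be approximated

We prove Theorem 3. Fix $K\ge3$. By the PCP theorem [3] and parallel repetition [19], the following problem is NP-hard over a suitable constant alphabet. We are given $m$ constraints, each on two distinct variables, and must distinguish between:

- **Yes:** some assignment satisfies all constraints.
- **No:** every assignment satisfies less than a $1/K^2$ fraction of them.

By repeating entries, we may assume that the allowed assignments of constraint $j$ are listed as $a_{j,1},\dots,a_{j,q}$, with the same $q\ge1$ for all $j$.

**Points and links.** The *points* are hubs $h_1,\dots,h_{3K}$ and, for each constraint $j$, a row of points $p_{j,s}$ with $q\le s\le3Kq$. A *link* is a pair of points of one of two kinds:

- a *spoke* $\{h_i,p_{j,iq}\}$;
- a *step* $\{p_{j,s-1},p_{j,s}\}$, labelled $a_{j,s'}$, where $s'\in[q]$ and $s'\equiv s\pmod q$.

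A *test* is either the set of all spokes of one row, or a set of $K$ steps from distinct rows whose labels give $K$ distinct values to one variable. The links in a test are pairwise disjoint. There are at most $m+(3Kqm)^K$ tests, a polynomial number.

**The graph.** The points form an independent set. For each test $T$ and each link $\{x,y\}\in T$, add two vertices $x^T,y^T$, called *copies*, and the path $x,x^T,y^T,y$. Join every two copies that belong to different tests. This encoding of tests is the one used for quartets in [12].

**No-instances have sim-width at least $K$.** Every branch decomposition has a cut with at least a third of the hubs, so at least $K$ hubs, on each side. We show that this cut separates the ends of $K$ links of one test.

If some row lies entirely on one side, then $K$ of its spokes are separated. Otherwise choose a separated step in every row. Suppose their labels give every variable fewer than $K$ values. Choosing one of these values independently at random for each variable satisfies each constraint with probability at least $1/K^2$, which is impossible in a no-instance. Hence $K$ of the chosen steps form a test.

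The paths of these $K$ links are disjoint, with no edges between them. Each contains an edge crossing the cut. These edges witness $\operatorname{sim}\ge K$.

**Yes-instances have linear mim-width at most $2$.** Fix a satisfying assignment, and let $a_{j,s_j}$ be its restriction to constraint $j$. For $i\in[3K]$, let segment $i$ of row $j$ consist of the points $p_{j,s}$ with
$$s_j+(i-1)q\le s<s_j+iq.$$
The segments partition the row, and segment $i$ contains $p_{j,iq}$. Order the points as follows: for $i=1,\dots,3K$, list $h_i$ and then segment $i$ of each row in turn, each in its natural order.

The *span* of a link is the closed interval between its ends in this order. The spokes of one row have disjoint spans. In a test made of steps, at most one label agrees with the satisfying assignment, and all other steps of the test join consecutive points. Consequently:

$(*)$ Every point lies in the spans of at most two links of any one test.

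Now replace each point $x$ in the order by a block consisting of its copies followed by $x$ itself. Consider a prefix $L$ of this vertex order. Choose a point $z$ such that all blocks before that of $z$ lie in $L$ and all blocks after it lie outside $L$.

Suppose that $l_1,l_2,l_3\in L$ and $r_1,r_2,r_3\notin L$ witness $\operatorname{mim}(L)\ge3$. A point in $L$ has no neighbour outside $L$, so all $l_i$ are copies. The only point that can occur among the $r_i$ is $z$, so we may assume $r_1,r_2$ are copies.

Nonadjacent copies belong to the same test. The non-edges $l_1r_2$, $l_3r_2$, $l_3r_1$ and $l_2r_1$ put these five copies in one test $T$. If $r_3$ is a copy, the non-edge $l_1r_3$ puts it in $T$ too. So all three edges $l_ir_i$ lie on paths of links of $T$.

For a link $\{x,y\}$ with $x$ before $y$, the vertices of its path appear in the order $x^T,x,y^T,y$. Hence the edges of that path leaving $L$ share a vertex. Our three disjoint edges therefore come from three different links of $T$. Each of these links has $z$ in its span, contradicting $(*)$. ∎

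## 5. What remains open

Theorem 1 does not settle $P_t$-free graphs of unbounded clique number. We use the clique bound both to bound the VC-dimension and to obtain the classes $V_i$. The exponent is large, and we have not tried to optimise it. Theorem 2 needs um to be small on both sides of each cut, so it does not cover Razgon's one-sided parameter or sim-width.
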